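\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Cb}{\overline{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{intro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Quasi-divisible convex sets are of polyhedral type}
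\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a discrete group of automorphisms of a properly convex open subset $\Om$ of real projective space. We characterize the finiteness of the Busemann volume of $\Om/\G$, in every dimension and with no assumption on $\partial\Om$ or on the ends. The volume is finite if and only if $\Om$ is covered by the translates of finitely many simplices, each of which is compact or a parabolic peak. These simplices can be chosen to form a signed fundamental domain. We deduce that the volume decays exponentially at infinity, that $\G$ has finitely many conjugacy classes of maximal unipotent subgroups, and that the Dirichlet--Lee domains are polytopes when $\G$ preserves a lattice.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Examples of quasi-divisible convex sets}

An open subset $\Om$ of $\PP^n=\PP^n(\R)$, $n\geq1$, is \emph{properly convex} if it is convex and bounded in some affine chart. It carries the Hilbert distance $d_\Om$ and the Busemann measure $\mu$. A discrete group $\G$ of projective automorphisms of $\Om$ \emph{quasi-divides} $\Om$ if the orbifold $M=\Om/\G$ has finite volume. We ask whether such an action can always be described by finitely many points of $\overline\Om$. Here are the cases in which the answer was known.

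The oldest example is the action of $\mathrm{SL}_m(\Z)$ on positive definite quadratic forms. By the reduction theory of Minkowski and Voronoi, this domain is covered by the translates of one polytope, some of whose faces lie in the boundary. Ash \cite{AMRT} extended this to the arithmetic groups of rational symmetric cones. For general arithmetic groups one has the Siegel sets of \cite{Bor}, and for lattices of rank one the fundamental domains of Garland and Raghunathan \cite{GR}. These results use the homogeneity of the space.

The first general result without homogeneity is due to Marquis \cite{Mar12}, in dimension $2$. He proved that a convex projective surface has finite volume exactly when it has finite type and parabolic holonomy at each end. Its Dirichlet--Lee domains are then finite polygons. A key estimate is that a \emph{peak}, that is, a triangle with one vertex on $\partial\Om$, has finite area when a parabolic element fixes this vertex. He left open the volume of peaks in higher dimension.

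When $\Om$ is strictly convex, Cooper, Long and Tillmann \cite{CLT} and Crampon and Marquis \cite{CM14} obtained the same picture in all dimensions. There are finitely many ends, each with the holonomy of a hyperbolic cusp. For reflection groups, Marquis \cite{Mar17} and Fl\'echelles and Hwang \cite{FH} determined which Coxeter polytopes have finite volume. In that case the polytope is given in advance.

Without strict convexity, the ends can be of other kinds. Bending produces manifolds of finite volume whose end groups contain elements of positive translation length \cite{BM}; these ends are generalized cusps in the sense of \cite{BCL}. In the example of $\mathrm{SL}_m(\Z)$, $m\geq3$, the group of the end is not even virtually solvable. To our knowledge, no finiteness theorem of Minkowski--Voronoi type was available for an arbitrary quasi-divisible convex set.

\subsection*{Description of the main results}

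In the statements below, $\Om\subset\PP^n$ is any properly convex open set and $\G$ is any discrete group of automorphisms of $\Om$. Torsion is allowed, and $\G$ is not assumed finitely generated.

We will define \emph{parabolic peaks} in all dimensions (Definition \ref{peak}). A parabolic peak is a simplex with one face in $\partial\Om$ and its other vertices in $\Om$. Its vertices at infinity are fixed by an increasing sequence of unipotent Lie groups attached to $\G$. These groups need not contain any nontrivial element of $\G$.

\begin{intro}[Theorem \ref{main}]\label{I1}
The following conditions are equivalent.
\begin{enumerate}[\rm(i)]
\item The orbifold $M=\Om/\G$ has finite volume.
\item The number of $\g\in\G$ with $d_\Om(x,\g x)\leq2$ tends to infinity when $x$ leaves the compact subsets of $M$. (If $\G$ is torsion-free: the injectivity radius tends to $0$.)
\item The set $\Om$ is covered by the translates of finitely many simplices, each of which is compact or a parabolic peak.
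\end{enumerate}
In particular, if $\G$ quasi-divides $\Om$, there is a convex polytope $\Pi\subset\overline\Om$ with $\Om\subset\G\cdot\Pi$.
\end{intro}

The last property is what Looijenga \cite{Loo} calls \emph{polyhedral type}, without his requirement that $\Pi$ be rational.

\begin{intro}[Proposition \ref{signed}]\label{I2}
If $\G$ quasi-divides $\Om$, there are finitely many $n$-simplices $\sigma_i\subset\overline\Om$ of finite volume, and signs $s_i=\pm1$, such that the family $(\g\sigma_i)$ is locally finite in $\Om$ and
\[
\sum_i\sum_{\g\in\G}s_i\,\mathbf 1_{\g\sigma_i}=1\qquad\text{almost everywhere on }\Om .
\]
\end{intro}

We then draw three consequences. Fix a point $o\in M$.

\begin{intro}[Theorem \ref{growth}]\label{I3}
If $\G$ quasi-divides $\Om$, there are constants $a,K>0$ such that $M\setminus B(o,R)$ has volume at most $Ke^{-aR}$, and such that $B(o,R)$ is covered by at most $K(R/r)^n$ sets of diameter at most $r$ whenever $K\leq r\leq R$.
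\end{intro}

\begin{intro}[Theorem \ref{cusps}]\label{I4}
A group that quasi-divides a properly convex open set has finitely many conjugacy classes of maximal unipotent subgroups.
\end{intro}

\begin{intro}[Theorem \ref{integral}]\label{I5}
If a subgroup of $\mathrm{GL}_{n+1}(\Z)$ quasi-divides $\Om$, then each of its Dirichlet--Lee domains is the intersection of $\Om$ with a convex polytope.
\end{intro}

For a group that does not preserve a lattice, we do not know how to remove the signs in Theorem \ref{I2}. Nor do we prove that each simplex meets only finitely many translates of the others. So the existence of a finite-sided fundamental domain in the usual sense remains open in that generality.

The paper is organized as follows. Section \ref{S1} collects some facts of Hilbert geometry, expressed through the order defined by the cone over $\Om$.

Section \ref{S2} studies the elements of $\G$ that are close to the identity at a given point. As in \cite{CM13,CLT}, they generate a nilpotent group. We call it parabolic or loxodromic according to whether or not its Lie algebra contains a nonzero nilpotent matrix. The main point is that, under condition (ii), loxodromic groups do not occur near infinity. We prove this by moving the point towards the thick part and arguing by induction on the dimension of the group. This general strategy goes back to Kazhdan and Margulis \cite{KM}, and was used in nonpositive curvature by Gromov \cite{BGS} and Gelander \cite{Gel}. Here there is no curvature bound, and the point is moved by positive operators.

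Section \ref{S3} shows that a parabolic peak maps properly to $M$ and has finite volume.

Section \ref{S4} proves Theorems \ref{I1} and \ref{I2}. We attach peaks along the boundary of a large compact part of $M$, and a degree argument shows that they fill the rest. This avoids any classification of the ends. Degree arguments of this kind appear in the degree one ideal triangulations of Neumann and Yang \cite{NY} and in the signed Shintani domains of Diaz y Diaz and Friedman \cite{DF}.

Section \ref{S5} proves Theorems \ref{I3}, \ref{I4} and \ref{I5}.

\section{Hilbert geometry}\label{S1}

Let $V=\R^d$, where $d=n+1$, and let $C\subset V$ be one of the two open cones over $\Om$. We identify $\G$ with a discrete group of linear maps that preserve $C$ and have determinant $\pm1$. We use the same letter for a vector of $C$ and for its images in $\Om$ and $M$. The letter $K$ denotes constants that may change from line to line.

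\subsection{The order of the cone}

Write $v\leq w$ if $w-v\in\Cb$. Let $\Cb{}^*$ be the cone of linear forms that are nonnegative on $C$. Each $x\in C$ defines a norm on $V$:
\[
|v|_x=\inf\{\lambda>0:\ -\lambda x\leq v\leq\lambda x\}=\sup_{\ell\in\Cb{}^*\setminus\{0\}}\frac{|\ell(v)|}{\ell(x)} .
\]
With the normalization of \cite{Mar12}, we have $d_\Om(x,y)=\log\big(|x|_y|y|_x\big)$. The associated operator norm $\|\cdot\|_x$ depends only on the image of $x$ in $\Om$, and
\begin{equation}\label{lip}
\|P\|_x\leq e^{d_\Om(x,y)}\|P\|_y,\qquad \|\g P\g^{-1}\|_{\g x}=\|P\|_x\quad(\g\in\G).
\end{equation}
An endomorphism $P$ is \emph{positive} if $P\Cb\subset\Cb$. In this case $\|P\|_x=|Px|_x$. In particular, a nonzero positive endomorphism vanishes nowhere on $C$.

For $\g\in\G$ and $v\in\Cb\setminus\{0\}$, put
\[
\delta_\g(v)=\inf\{r\geq0:\ e^{-r}v\leq\g v\leq e^rv\}\in[0,\infty].
\]
The inequalities in this definition are linear in $v$. Hence
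\begin{equation}\label{max}
\delta_\g(v+w)\leq\max\big(\delta_\g(v),\delta_\g(w)\big),
\end{equation}
and $\delta_\g(Pv)\leq\delta_\g(v)$ if $P$ is positive, commutes with $\g$, and $Pv\neq0$.

For $x\in C$, the norms $\|\g\|_x$ and $\|\g^{-1}\|_x$ are at least $1$. Their maximum is $e^{\delta_\g(x)}$ and their product is $e^{d_\Om(x,\g x)}$. So $\delta_\g(x)\leq d_\Om(x,\g x)\leq2\delta_\g(x)$. If $\|\g-1\|_x\leq\e\leq\frac12$, then $\delta_\g(x)\leq2\e$ and the eigenvalues of $\g$ are within $\e$ of $1$. There is a converse.

\begin{lemm}\label{theta}
For every $\e>0$ there is $\theta(\e)\in(0,\e]$ with the following property. If $\delta_\g(x)\leq\theta(\e)$ and all eigenvalues of $\g$ are within $\theta(\e)$ of $1$, then $\|\g-1\|_x<\e$.
\end{lemm}

\begin{proof}
The space of norms on $V$ is compact modulo $\mathrm{GL}(V)$. So a sequence of counterexamples would give, in the limit, a unipotent isometry of a norm that is not the identity. This is impossible.
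\end{proof}

\subsection{The Busemann measure}

By Benz\'ecri's theorem \cite{Ben}, the projective group acts cocompactly on the space of pointed properly convex open subsets of $\PP^n$. Hence, given $x\in C$, there are linear coordinates $(v_0,\dots,v_n)$ with the following properties, for a constant $K$ depending only on $n$:
\begin{itemize}
\item $x=(1,0,\dots,0)$, and $|\cdot|_x$ is $K$-equivalent to the Euclidean norm;
\item in the chart $\{v_0=1\}$, the set $\Om$ lies between the Euclidean balls of radii $1/K$ and $K$ around $x$.
\end{itemize}
On the Hilbert ball $B(x,r)$, the measure $\mu$ is then comparable to the Lebesgue measure of the chart, with constants depending only on $n$ and $r$. In particular, Hilbert balls of radius $1$ have volume bounded below.

\begin{lemm}\label{slab}
Let $x\in C$, let $E\subset\{y:\ e^{-r}x\leq y\leq e^rx\}$ be compact, and let $v\in V$. Let $\varphi$ be a linear form with $\varphi(v)=1$ and $|\varphi|\leq h$ on $E$. Then the image of $E$ in $\Om$ has volume at most $Kh|v|_x$, where $K$ depends only on $n$ and $r$.
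\end{lemm}

\begin{proof}
In the chart above, this image lies in $B(x,2r)\cap\{|\varphi|\leq e^rh\}$. The Euclidean norm $\|\varphi\|$ is at least $1/(K|v|_x)$. In a fixed bounded subset of the chart, the set $\{|\varphi|\leq s\|\varphi\|\}$ has Lebesgue measure at most $Ks$.
\end{proof}

\subsection{The thick parts}

For $x\in\Om$, put
\[
\eta(x)=\min\Big(1,\ \min_{\g\neq1}\|\g-1\|_x\Big),\qquad m(x)=\#\{\g\in\G:\ d_\Om(x,\g x)\leq2\}.
\]
Both functions are $\G$-invariant. The function $\eta$ is positive, and $\log\eta$ is $1$-Lipschitz by \eqref{lip}.

\begin{lemm}\label{ball}
There is $K$, depending only on $n$, such that $\frac1{4\eta(x)}\leq m(x)\leq K\eta(x)^{-d^2}$. The ball of radius $1$ around $x$ in $M$ has volume at least $\eta(x)^{d^2}/K$.
\end{lemm}

\begin{proof}
Suppose that $\|\g-1\|_x=\eta(x)\leq\frac14$. The powers $\g^j$, $0\leq j\leq1/(4\eta(x))$, are distinct and move $x$ by at most $1$. This gives the lower bound. The elements counted by $m(x)$ satisfy $\|\g^{\pm1}\|_x\leq e^2$, so they are $e^{-2}\eta(x)$-separated for $\|\cdot\|_x$. This gives the upper bound. Finally, the projection of $B(x,1)$ to $M$ is at most $m(x)$-to-one.
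\end{proof}

Condition (ii) of Theorem \ref{I1} is therefore equivalent to
\begin{equation}\label{H}\tag{H}
\text{for every $\eta_0>0$, the subset $\{\eta\geq\eta_0\}$ of $M$ is compact.}
\end{equation}
If $\G$ is torsion-free, this says that the injectivity radius tends to $0$. Indeed, the injectivity radius is small when $\eta$ is small, and $m$ is large when the injectivity radius is small.

\begin{coro}\label{easy}
If $M$ has finite volume, then \eqref{H} holds.
\end{coro}

\begin{proof}
By Lemma \ref{ball}, the closed set $\{\eta\geq\eta_0\}$ contains no infinite $2$-separated subset. So it is bounded in the proper metric space $M$.
\end{proof}

We will use the following observation twice.

\begin{lemm}\label{recur}
Let $(x_k)$ be a sequence in $\Om$ that is bounded in $M$. Let $A\subset\G$ be a finite set such that $\delta_g(x_k)$ is bounded for each $g\in A$. After passing to a subsequence, there are $\g_k\in\G$ that commute with $A$ and such that $(\g_kx_k)$ is bounded in $\Om$.
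\end{lemm}

\begin{proof}
Choose $\g_k$ with $(\g_kx_k)$ bounded. For $g\in A$, the elements $\g_kg\g_k^{-1}$ lie in a finite set, so we may assume that they do not depend on $k$. Replace $\g_k$ by $\g_1^{-1}\g_k$.
\end{proof}

\section{Dynamics of small elements}\label{S2}

\subsection{Classification}

For $x\in\Om$ and $0<\e\leq\frac12$, consider the finite set
\[
S_\e(x)=\{g\in\G:\ \|g-1\|_x<\e\}.
\]
For $g\in S_\e(x)$, define $\log g$ by its power series. It is a polynomial in $g$, and $\|\log g\|_x\leq2\|g-1\|_x$. Let $\fn_\e(x)$ be the real Lie algebra generated by these logarithms.

\begin{fact}[Zassenhaus, Kazhdan--Margulis]\label{zass}
There is $\e_0>0$, depending only on $n$, such that $\fn_\e(x)$ is nilpotent for all $x$ and all $\e\leq\e_0$.
\end{fact}

Indeed, there is a neighbourhood of $1$ in $\mathrm{GL}(V)$ whose intersection with any discrete subgroup lies in a connected nilpotent subgroup \cite[Theorem 8.16]{Rag}. Up to conjugation, $|\cdot|_x$ is uniformly equivalent to a fixed norm, so this applies to $S_\e(x)$. The Zariski closure of a connected nilpotent group is the product of a unipotent group and a central torus. So the nilpotent parts of the logarithms lie in a Lie algebra of nilpotent matrices, and their semisimple parts commute with this algebra and with each other.

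We take $\e_0\leq1/(16d^2)$, small enough for the Campbell--Hausdorff formula to apply to commutators. For $g,h\in S_\e(x)$ we have
\begin{equation}\label{comm}
\|[g,h]-1\|_x\leq8\,\|g-1\|_x\|h-1\|_x\leq\tfrac12\|g-1\|_x .
\end{equation}

By a \emph{small set} we mean a set $S=S_\e(x)$ with $\e\leq\e_0$. We write $\fn=\fn_\e(x)$, and $\R[S]$ for the associative algebra generated by $S$. It contains $\fn$ and the group $\exp\fn$. By Lie's theorem, $\R[S]$ is triangular in some basis of $V\otimes\mathbb C$. So the nilpotent matrices in $\fn$ form an ideal $\fu$, which contains $[\fn,\fn]$.

\begin{defi}
The small set $S$, or the algebra $\fn$, is \emph{parabolic} if $\fu\neq0$. It is \emph{loxodromic} if $\fu=0$.
\end{defi}

A loxodromic algebra is abelian, and may be zero.

\begin{rem}
A Jordan block is not enough to make a set parabolic. If $g$ is a quasi-hyperbolic element of $\mathrm{SL}_3(\R)$ in the sense of \cite{Mar12}, the algebra $\R\log g$ is loxodromic for us.
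\end{rem}

\subsection{Parabolic dynamics}

Let $S=S_\e(x)$ be parabolic. Put
\[
L(S)=\{v\in V:\ \fu v=0\},\qquad F(S)=\Cb\cap L(S).
\]
Since $\fu$ is an ideal, $S$ preserves $L(S)$ and $F(S)$.

\begin{defi}\label{cuspvec}
A nonzero vector $c\in F(S)$ is a \emph{cusp vector} for $S$ if there is a constant $K$ such that:
\begin{enumerate}[(a)]
\item $\delta_g(c)\leq K$ for all $g\in S$;
\item some nonzero positive $T\in\R[S]$ vanishes on $L(S)$ and satisfies $Tx\leq Kc$;
\item some $v\in V\setminus L(S)$ satisfies $|v|_{x+tc}\leq Kt^{-1/2}$ for all $t\geq1$.
\end{enumerate}
\end{defi}

Up to changing $K$, the point $x$ in (b) and (c) may be replaced by any point of a given compact subset of $C$.

\begin{prop}\label{vector}
The cone $F(S)$ is nonzero and contained in $\partial C$. Every point of its relative interior is a cusp vector for $S$.
\end{prop}

The proof uses the fact that $\G$ is nearly dense in $\exp\fn$.

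\begin{lemm}\label{dense}
Every element of $\exp\fn$ can be written as $\g b$, and also as $b'\g'$, where $\g,\g'\in\langle S\rangle$, and $b,b'\in\exp\fn$ are within $\frac14$ of $1$ for $\|\cdot\|_x$.
\end{lemm}

\begin{proof}
By \eqref{comm}, $S$ is closed under commutators. The logarithm of an iterated commutator equals the corresponding iterated bracket, modulo the next term of the lower central series. So $\fn$ has a basis $X_i=\log g_i$, $1\leq i\leq r\leq d^2$, with $g_i\in S$, such that $X_i,\dots,X_r$ span an ideal $\fn_i$ for each $i$.

An element of $\exp\fn$ has the form $\exp(sX_1)h$ with $h\in\exp\fn_2$. Write $s=k+s_1$ with $k\in\Z$ and $|s_1|\leq1$. The element becomes $g_1^k\,h'\exp(s_1X_1)$ with $h'\in\exp\fn_2$. By induction it equals $\g b$, where $b=\exp(s_rX_r)\cdots\exp(s_1X_1)$ and $|s_i|\leq1$. We have $\|b^{\pm1}-1\|_x\leq e^{2d^2\e}-1\leq\frac14$. The second form follows by taking inverses.
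\end{proof}

\begin{proof}[Proof of Proposition \ref{vector}]
Write $L=L(S)$ and $F=F(S)$.

We first construct $T$. Let $P\in\R[S]$ be positive with $\fu P\neq0$; we start from $P=1$. Choose $Y\in\fu$ with $YP\neq0$, and let $k\geq1$ be maximal with $Y^kP\neq0$. Write $\exp(sY)=b_s\g_s$ as in Lemma \ref{dense}. Along a sequence $s\to+\infty$, the $b_s$ converge to an invertible $b\in\R[S]$, and
\[
k!\,s^{-k}\g_sP\longrightarrow b^{-1}Y^kP .
\]
The limit is a nonzero positive element of $\R[S]$. We replace $P$ by it and repeat. Each step multiplies by a strictly triangular matrix, so the process stops. We obtain a nonzero positive $T\in\R[S]\,\fu$ with $\fu T=0$. Thus $T$ vanishes on $L$ and maps $C$ into $F\setminus\{0\}$. It follows that $F\neq\{0\}$ and $L\cap C=\varnothing$.

Let $c$ be in the relative interior of $F$. Every vector of $F$ is at most a multiple of $c$. This gives (a) and (b).

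For (c), let $B=\{y:\ |y-x|_x\leq\frac12\}$. If $\|b-1\|_x\leq\frac14$ and $y\in B$, then $|by-x|_x<1$, so $by\in C$. By Lemma \ref{dense}, the closed convex cone $C'$ generated by $(\exp\fn)B$ is contained in $\Cb$. It is invariant under $\exp\fn$.

Let $w\in C'\setminus L$. Choose $Y\in\fu$ with $Yw\neq0$, and let $k$ be maximal with $Y^kw\neq0$. Letting $s\to\pm\infty$ in $\exp(sY)w\in C'$, we see that $Y^kw\in C'$ and that $k$ is even. Starting from $w=x$ and repeating, we reach a triple $(w,Y,k)$ with $Y^kw\in F$.

Put $v=Y^{k-1}w$. Then $Yv\neq0$, so $v\notin L$. Let $\ell\in\Cb{}^*$ and $s\geq1$. We have $\ell(Y^kw)\leq K\ell(c)$, and $|\ell(Y^jw)|\leq K\ell(x)$ for $j\leq k-2$. So the two inequalities $\ell(\exp(\pm sY)w)\geq0$ give
\[
|\ell(v)|\leq K\big(s\,\ell(c)+s^{-1}\ell(x)\big).
\]
For $s=\sqrt t$, the right side is $Kt^{-1/2}\ell(x+tc)$.
\end{proof}

There is a canonical cusp vector, which $S$ moves very little.

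\begin{lemm}\label{bary}
Let $F\subset\Cb$ be a nonzero closed convex cone, and let $c_F(x)$ be the barycentre of $Q_x=\{v\in F:\ v\leq x\}$. Then $c_F(x)$ lies in the relative interior of $F$. If $g\in\G$ preserves $F$, then $\delta_g(c_F(x))\leq(2d+1)\,\delta_g(x)$.
\end{lemm}

\begin{proof}
The set $Q_x$ is a convex body in the span of $F$, whose dimension we call $k$. This gives the first claim. Put $\delta=\delta_g(x)$. We have $gQ_x=Q_{gx}$ and $e^{-\delta}Q_x\subset Q_{gx}\subset e^\delta Q_x$. Hence
\[
\int_{Q_{gx}}v\,dv\leq e^{(k+1)\delta}\int_{Q_x}v\,dv,\qquad \mathrm{vol}(Q_{gx})\geq e^{-k\delta}\,\mathrm{vol}(Q_x).
\]
So $g\,c_F(x)\leq e^{(2k+1)\delta}c_F(x)$. The same holds for $g^{-1}$.
\end{proof}

\subsection{Loxodromic dynamics}

The goal of this subsection is the following statement.

\begin{prop}\label{nolox}
Assume \eqref{H}. For every $\e\leq\e_0$ there is $\eta_1>0$ such that $S_\e(x)$ is parabolic whenever $\eta(x)<\eta_1$.
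\end{prop}

We need two lemmas. The first says that a fixed loxodromic algebra contains no very small element, whatever the base point.

\begin{lemm}\label{rho}
Let $\fa\subset\mathrm{End}(V)$ be an abelian Lie algebra with no nonzero nilpotent element. There is $\rho(\fa)>0$, invariant under conjugation by $\G$, with the following property. If $y\in\Om$, $g\in S_{\e_0}(y)\setminus\{1\}$ and $\log g\in\fa$, then $\|g-1\|_y\geq\rho(\fa)$.
\end{lemm}

\begin{proof}
The spectral radius is a norm on $\fa$. Since $\G$ is discrete, it is bounded below on the set of $X\in\fa$ with $\exp X\in\G\setminus\{1\}$. The spectral radius of $\log g$ is at most $2\|g-1\|_y$.
\end{proof}

Let $\fz$ be the algebra of endomorphisms for which every extreme vector of $\Cb$ is an eigenvector. It is diagonal in any basis of extreme vectors, so Lemma \ref{rho} applies to it.

\begin{lemm}\label{descent}
Assume \eqref{H}. Let $\e\leq\e_0$ and $\e'=\frac12\theta(\e/3)$. Suppose that $\fa=\fn_\e(x)$ is loxodromic, that $\fa\not\subset\fz$, and that $\fn_{\e'/6}(x)=\fa$. Then there is $y\in\Om$ with
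\[
\fn_{\e'/2}(y)\subsetneq\fn_{\e'}(y)=\fa .
\]
\end{lemm}

\begin{proof}
Let $\cA=\R[S_\e(x)]$; this algebra is commutative. For $y\in C$, let $r(y)$ be the infimum of the $r\leq\e_0$ such that $\fa$ is spanned by $\fa\cap\log S_r(y)$, with $r(y)=\e_0$ if there is no such $r$. By \eqref{lip}, $\log r$ is $1$-Lipschitz. So $r<\e'/2$ on the open cone
\[
B=\{x'\in C:\ d_\Om(x,x')<1\}.
\]
Note that any set $A$ whose logarithms span $\fa$ generates $\cA$ as an algebra with unit.

\medskip
\emph{Step 1. If $y\in C$, $r(y)<\e'$, and $Py\in B$ for some positive $P\in\cA$, then $S_{\e'}(y)\subset S_\e(x)$.}

Choose $A\subset S_{\e'}(y)$ whose logarithms span $\fa$, and let $g\in S_{\e'}(y)$. Suppose first that $g$ commutes with $A$. Then it commutes with $P$, so $\delta_g(Py)\leq\delta_g(y)\leq2\e'$. Its eigenvalues are within $\e'$ of $1$. By Lemma \ref{theta}, $\|g-1\|_{Py}<\e/3$. So $g\in S_\e(x)$ by \eqref{lip}.

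Suppose now that $g$ does not commute with $A$. Take successive nontrivial commutators with elements of $A$. By \eqref{comm}, we end with a nontrivial commutator $h\in S_{\e'}(y)$ that commutes with $A$. By the first case, $\log h\in\fa$. But $h$ is a commutator in a triangular group, so $\log h$ is nilpotent. This is a contradiction.

\medskip
If a point $y$ as in Step 1 has $r(y)=\e'/2$, it satisfies the conclusion of the lemma. We assume that there is no such point and derive a contradiction.

\medskip
\emph{Step 2. Choice of a positive operator.}

Write $1=e_1+\dots+e_k$, where the $e_i$ are nonzero, positive, mutually orthogonal idempotents of $\cA$ and $k$ is maximal. Each extreme vector of $\Cb$ lies in one of the spaces $e_iV$. Since $\fa\not\subset\fz$, we may assume that $\fa$ does not act on $e_1V$ by scalars.

The positive elements of $e_1\cA$ form a nonzero closed convex cone that contains no line. It is stable under multiplication by the commuting elements of $S_\e(x)$. By the Perron--Frobenius theorem, applied to these elements in turn, it contains a common eigenvector $T$. Thus $\cA T=\R T$, and so $T\notin\R e_1$. After scaling, $T^2=\lambda T$ with $\lambda\in\{0,1\}$. For $x'\in B$ and $t\geq0$, put
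\[
y_t=(1+tT)^{-1}x'=x'-\frac t{1+\lambda t}\,Tx' .
\]
By continuity and our assumption, $r(y_t)<\e'/2$ as long as $y_t$ stays in $C$.

\medskip
\emph{Step 3. The path $y_t$ never leaves $C$.}

Suppose that it first meets $\partial C$ at $z=y_{t_0}$. By Step 1, there is a fixed set $A\subset S_\e(x)$, whose logarithms span $\fa$, such that $A\subset S_{\e'}(y_t)$ along a sequence $t\uparrow t_0$. Hence $gz\leq2z$ for $g\in A$. Choose $\ell\in\Cb{}^*\setminus\{0\}$ with $\ell(z)=0$. If $h$ is a product of $j$ elements of $A$, then $0\leq hz\leq2^jz$, so $\ell(hz)=0$. These products span $\cA$. So $\ell$ vanishes at $(1+t_0T)z=x'\in C$, which is absurd.

It follows that $\lambda=1$, since otherwise $-Tx'\in\Cb$. Thus $T$ is a projection, and letting $t\to\infty$ gives $(1-T)B\subset\Cb$. In particular $z=(1-T)x$ is an interior point of $\Cb\cap\ker T$ in $\ker T$.

\medskip
\emph{Step 4. The projection $1-T$ is positive.}

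Take $x'=x$. By Step 1 and Lemma \ref{rho}, $\eta(y_t)\geq\min(\e',\rho(\fa))$. By \eqref{H}, the path $y_t$ is bounded in $M$. Choose $A$ as in Step 3, along a sequence $t_j\to\infty$. Lemma \ref{recur} gives elements $\g_j$ that commute with $A$, hence with $T$, such that $\g_jy_{t_j}$ is bounded in $\Om$.

Let $v\in C$. Suitable positive multiples $v_j$ of $\g_j^{-1}v$ satisfy $K^{-1}y_{t_j}\leq v_j\leq Ky_{t_j}$. Since $y_{t_j}\to z$, we may assume that $v_j\to w$, with $K^{-1}z\leq w\leq Kz$. Applying $T$ gives $Tw=0$. As $w\geq K^{-1}z$, the vector $w$ is also interior to $\Cb\cap\ker T$. The vectors $(1-T)v_j\in\ker T$ tend to $w$, so they lie in $\Cb$ for large $j$. Applying $\g_j$, we get $(1-T)v\in\Cb$.

\medskip
Now $e_1=T+e_1(1-T)$ is a sum of two nonzero positive orthogonal idempotents of $\cA$. This contradicts the maximality of $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nolox}]
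We prove the following by induction on $k$: for every $\e\leq\e_0$, the function $\eta$ is bounded below on the set of $x$ such that $\fa=\fn_\e(x)$ is loxodromic of dimension at most $k$. For $k=0$ we have $\eta(x)\geq\e$. For $k\geq1$, let $\e'$ be as in Lemma \ref{descent}. There are three cases.
\begin{itemize}
\item If $\fn_{\e'/6}(x)\neq\fa$, apply the induction hypothesis with $\e'/6$.
\item If $\fa\subset\fz$, then $\eta(x)\geq\min(\e,\rho(\fz))$.
\item Otherwise, let $y$ be given by Lemma \ref{descent}. The induction hypothesis with $\e'/2$ bounds $\eta(y)$ from below. By \eqref{H}, a translate of $y$ lies in a fixed compact subset of $\Om$. On this compact set, $S_{\e'}$ takes finitely many values. So $\fa=\fn_{\e'}(y)$ lies in one of finitely many $\G$-conjugacy classes, and $\eta(x)\geq\min(\e,\rho(\fa))$ is bounded below.\qedhere
\end{itemize}
\end{proof}

\section{Parabolic peaks}\label{S3}

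In this section $\G$ is any discrete group of automorphisms of $\Om$; condition \eqref{H} is not used.

\begin{defi}\label{peak}
Let $S_1\subset\dots\subset S_q$ be parabolic small sets, with $1\leq q\leq n$, and let $c_j$ be a cusp vector for $S_j$. Let $y_1,\dots,y_p\in C$, with $p\geq1$. The convex hull $\sigma\subset\overline\Om$ of $y_1,\dots,y_p,c_1,\dots,c_q$ is a \emph{parabolic peak}. We allow this simplex to be degenerate.
\end{defi}

We have $L(S_1)\supset\dots\supset L(S_q)$. So the face spanned by the $c_j$ lies in $F(S_1)\subset\partial C$. The points of $\sigma\cap\Om$ are represented by the vectors
\begin{equation}\label{param}
y+t_1c_1+\dots+t_qc_q,\qquad y\in\mathrm{conv}(y_1,\dots,y_p),\quad t_j\geq0 .
\end{equation}

\subsection{Properness}

\begin{prop}\label{proper}
For a parabolic peak $\sigma$, the projection $\sigma\cap\Om\to M$ is proper. Hence the family $(\g\sigma)_{\g\in\G}$ is locally finite in $\Om$.
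\end{prop}

\begin{proof}
Let $(x_k)$ be a sequence of the form \eqref{param} with $\max_jt_j\to\infty$, and suppose that it is bounded in $M$. We may assume that each $t_i$ is bounded or tends to infinity. Let $j$ be the first index with $t_j\to\infty$. Then
\[
x_k=y'_k+\sum_{i\geq j}t_ic_i,
\]
where $y'_k$ stays in a compact subset of $C$.

For $i\geq j$ we have $S_j\subset S_i$. By (a) and \eqref{max}, $\delta_g(x_k)$ is bounded for each $g\in S_j$. Let $\g_k$ be given by Lemma \ref{recur} for $A=S_j$, and let $T\in\R[S_j]$ be given by (b). Since $\g_k$ commutes with $T$, the norms $\|T\|_{x_k}=\|T\|_{\g_kx_k}$ are bounded away from $0$.

On the other hand, $T$ is positive and vanishes on $c_i$ for $i\geq j$. So
\[
\|T\|_{x_k}=|Ty'_k|_{x_k}\leq K|c_j|_{x_k}\leq K/t_j\longrightarrow0,
\]
a contradiction.
\end{proof}

\subsection{The volume of a peak}

\begin{prop}\label{volume}
For a parabolic peak $\sigma$, there are $a,K>0$ such that, for all $\tau\geq1$, the points \eqref{param} with $\max_jt_j\geq\tau$ form a subset of $\Om$ of volume at most $K\tau^{-a}$. In particular $\mu(\sigma\cap\Om)<\infty$.
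\end{prop}

\begin{proof}
Cut the range of each $t_j$ into the intervals $[0,1],[1,2],[2,4],\dots$. This divides the vectors \eqref{param} into compact boxes. Let $E$ be one of them. Let $\tau_j\geq1$ be the upper end of its $j$-th interval, and put
\[
\tau=\max_j\tau_j,\qquad x=y_1+\sum_j\tau_jc_j .
\]
Every vector of $E$ lies between $K^{-1}x$ and $Kx$, with $K$ independent of $E$.

Let $j$ be the first index such that $\tau_j\geq\tau^{4^{j-q}}$. For $i<j$ we have $\tau_i<\tau^{4^{i-q}}\leq\tau_j^{1/4}$. Let $v_j\notin L(S_j)$ be given by (c). Fix a linear form $\varphi_j$ that vanishes on $L(S_j)$, with $\varphi_j(v_j)=1$. It vanishes on $c_i$ for $i\geq j$, so
\[
|\varphi_j|\leq K\tau_j^{1/4}\quad\text{on }E .
\]
Since $x\geq y_1+\tau_jc_j$, we also have $|v_j|_x\leq K\tau_j^{-1/2}$. By Lemma \ref{slab}, the image of $E$ in $\Om$ has volume at most
\[
K\tau_j^{-1/4}\leq K\tau^{-4^{-q}} .
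\]
There are at most $(k+1)^q$ boxes with $\tau=2^k$. Summing over $k$ proves the proposition, with any $a<4^{-q}$.
\end{proof}

\section{Existence of a signed fundamental domain}\label{S4}

We can now prove the main result. A simplex is called \emph{compact} if all its vertices lie in $\Om$.

\begin{theo}\label{main}
The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $M$ has finite volume;
\item condition \eqref{H} holds;
\item $\Om$ is covered by the translates of finitely many compact simplices and parabolic peaks.
\end{enumerate}
\end{theo}

The implication that remains to be proved is contained in the next statement.

\begin{prop}\label{signed}
Assume \eqref{H}. There are finitely many nondegenerate $n$-simplices $\sigma_i$, each compact or a parabolic peak, and signs $s_i=\pm1$, such that
\[
\sum_i\sum_{\g\in\G}s_i\mathbf 1_{\g\sigma_i}=1
\]
on $\Om$, outside a countable union of hyperplanes. The family $(\g\sigma_i)$ is locally finite in $\Om$ and covers $\Om$.
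\end{prop}

\begin{proof}
Fix $o\in\Om$. Choose $\e\leq\e_0$ such that
\begin{equation}\label{choice}
(4d+3)\,\e\leq\theta\big(\eta(o)/3\big),
\end{equation}
and let $\eta_1$ be given by Proposition \ref{nolox} for $2^{-n}\e$.

\medskip
\emph{Step 1. A compact part.}

A smooth proper action of a discrete group admits an equivariant triangulation \cite{Ill}. Fix one for $\Om$. By \eqref{H}, there is a $\G$-invariant union $\Om_0$ of closed $n$-simplices, finite modulo $\G$, whose interior contains $\{\eta\geq\eta_1\}$ and $B(o,3)$.

Subdivide barycentrically, at least once, until the simplices of $\Om_0$ have diameter at most $\log2$. Each vertex $v$ then has a $\G$-invariant \emph{type} $i(v)\in\{0,\dots,n\}$: the dimension of the simplex of which it is the barycentre. The vertices of a simplex have distinct types, and we always list them by increasing type. An element of $\G$ that preserves an $n$-simplex fixes it pointwise, and is therefore trivial.

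Let $Z_0$ be the sum of the $n$-simplices of $\Om_0$, with the signs given by an orientation of $\Om$. Its boundary $\partial Z_0$ is a signed sum of $(n-1)$-simplices in the frontier of $\Om_0$. Each of them is a face of exactly one $n$-simplex of $\Om_0$, so $\G$ permutes them freely.

\medskip
\emph{Step 2. The points at infinity.}

For a vertex $v$ of $\partial Z_0$, put
\[
S(v)=S_{2^{i(v)-n}\e}(v).
\]
Since $\eta(v)<\eta_1$, this set is parabolic. If $(v_0,\dots,v_{n-1})$ is a simplex of $\partial Z_0$, then \eqref{lip} gives
\begin{equation}\label{nested}
S(v_0)\subset S(v_1)\subset\dots\subset S(v_{n-1}).
\end{equation}

Lift all vertices to $C$ equivariantly; this is possible because their stabilizers are finite. For a vertex $v$ of $\partial Z_0$, let $c(v)=c_F(v)$ be the barycentre of Lemma \ref{bary}, for $F=F(S(v))$. The map $v\mapsto c(v)$ is equivariant. By Proposition \ref{vector}, $c(v)$ is a cusp vector for $S(v)$. By Lemma \ref{bary},
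\begin{equation}\label{small}
\delta_g(c(v))<(4d+3)\,\e\qquad\text{for all }g\in S(v).
\end{equation}

\medskip
\emph{Step 3. A cycle.}

We now regard a list of nonzero vectors of $\Cb$ as the straight singular simplex that they span in $\overline\Om$. Let $Z_0'$ be the chain obtained from $Z_0$ by replacing each simplex by the straight simplex with the same vertices. On the simplices of $\partial Z_0'$ and their faces, consider the prism operator
\[
D(v_0,\dots,v_k)=\sum_{i=0}^k(-1)^i\big(v_0,\dots,v_i,c(v_i),\dots,c(v_k)\big).
\]
It satisfies $\partial D+D\partial=c-\mathrm{id}$, where $c(v_0,\dots,v_k)=(c(v_0),\dots,c(v_k))$. Hence the chain
\[
Z=Z_0'+D(\partial Z_0')
\]
has boundary $c(\partial Z_0')$.

By \eqref{nested}, each simplex of $D(\partial Z'_0)$ is a parabolic peak, and each simplex of $c(\partial Z'_0)$ lies in $\partial\Om$. The group $\G$ permutes the terms of $Z$ freely, with finitely many orbits. By Proposition \ref{proper}, $Z$ is locally finite in $\Om$. Its boundary does not meet $\Om$. So the local degree of $Z$ is defined at every point of $\Om$ and is locally constant. It is therefore constant.

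\medskip
\emph{Step 4. The degree is one.}

Let $x\in\Om$ belong to one of the peaks built on a simplex $(v_0,\dots,v_{n-1})$ of $\partial Z_0'$. Choose $g\neq1$ in $S(v_0)$. By \eqref{nested}, $g$ lies in every $S(v_i)$. So \eqref{max} and \eqref{small} give $\delta_g(x)\leq(4d+3)\e$. The eigenvalues of $g$ are within $\e$ of $1$. By \eqref{choice} and Lemma \ref{theta}, $\eta(x)<\eta(o)/3$. Thus no peak meets $B(o,1)$, and $Z$ and $Z_0'$ have the same degree at $o$.

Hilbert balls are convex. So the homotopy along segments from $Z_0$ to $Z_0'$ keeps each simplex within $\log 2$ of each of its vertices. In particular it is locally finite, and the boundary never meets $o$. Hence $Z_0'$ has the same degree at $o$ as $Z_0$, which is $1$.

\medskip
\emph{Step 5. Conclusion.}

Give each nondegenerate term of $Z$ the sign obtained by multiplying its coefficient by its orientation. This sign is $\G$-invariant, since an element that reverses the orientation of $\Om$ changes both factors. Let the $\sigma_i$ represent the orbits of nondegenerate terms, and let $s_i$ be their signs. Outside the degenerate terms and the proper faces of the others, the sum in the statement is the local degree of $Z$, so it equals $1$. In particular the union of the $\g\sigma_i$ is dense in $\Om$. It is closed in $\Om$ by local finiteness, so it contains $\Om$.
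\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Corollary \ref{easy} gives (i)$\Rightarrow$(ii). Proposition \ref{signed} gives (ii)$\Rightarrow$(iii). Proposition \ref{volume} gives (iii)$\Rightarrow$(i).
\end{proof}

The polytope $\Pi$ of Theorem \ref{I1} is the convex hull of the $\sigma_i$.

\begin{rem}
Integrating the identity of Proposition \ref{signed} over a fundamental domain gives $\mu(M)=\sum_is_i\,\mu(\sigma_i\cap\Om)$.
\end{rem}

\section{Applications}\label{S5}

From now on $\G$ quasi-divides $\Om$. We fix $o\in C$ and simplices $\sigma_i$ as in Proposition \ref{signed}.

\subsection{Geometry at infinity}

\begin{theo}\label{growth}
There are $a,K>0$ such that the balls $B_M(o,R)$ of $M$ have the following properties.
\begin{enumerate}[\rm(1)]
\item The complement of $B_M(o,R)$ has volume at most $Ke^{-aR}$.
\item On this complement, $\eta\leq Ke^{-aR}$.
\item If $K\leq r\leq R$, then $B_M(o,R)$ is covered by at most $K(R/r)^n$ sets of diameter at most $r$.
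\end{enumerate}
\end{theo}

\begin{proof}
The point \eqref{param} is at distance at most $K+\log(1+\max_jt_j)$ from $o$. So, for large $R$, the complement of $B_M(o,R)$ is covered by the parts of the peaks where $\max_jt_j\geq e^{R-K}$. Proposition \ref{volume} gives (1). Statement (2) follows from (1) and Lemma \ref{ball}, after decreasing $a$.

For (3), let $x\in B_M(o,R)$ with $R\geq1$. Then $\eta(x)\geq e^{-R}\eta(o)$, so $B_M(x,1)$ has volume at least $e^{-d^2R}/K$. By Proposition \ref{volume}, there is $\lambda>0$, independent of $R$, such that the parts of the peaks where $\max_jt_j\geq e^{\lambda R}$ have smaller total volume. So $x$ is within distance $1$ of the image of a compact simplex, or of a point \eqref{param} with all $t_j\leq e^{\lambda R}$.

Cut the range $[0,\lambda R]$ of each $\max(0,\log t_j)$ into intervals of length $r/3$. This divides the relevant part of each peak into at most $(3\lambda R/r+1)^n$ sets of diameter at most $2r/3+K$. If $r$ is large enough, their $1$-neighbourhoods, and those of the compact simplices, have diameter at most $r$.
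\end{proof}

\subsection{Finiteness of the unipotent cusps}

\begin{theo}\label{cusps}
The group $\G$ has finitely many conjugacy classes of maximal unipotent subgroups.
\end{theo}

We first make a unipotent subgroup small, at a rate that does not depend on the subgroup. Recall that a discrete unipotent group is finitely generated \cite[Chapter II]{Rag} and has polynomial growth.

\begin{lemm}\label{average}
Let $U\subset\G$ be a unipotent subgroup, with a finite generating set $A$. For every large enough $s$ there is $x_s\in\Om$ with
\[
d_\Om(o,x_s)<4d\log s\qquad\text{and}\qquad\|g-1\|_{x_s}\leq K/s\quad(g\in A),
\]
where $K$ depends only on $n$.
\end{lemm}

\begin{proof}
Let $|u|$ denote the word length in $U$. Since $U$ is strictly triangular up to the identity, expanding a product of generators gives $\|u^{\pm1}\|_o\leq K_U(1+|u|)^{d-1}$. Let $\nu$ be the probability measure on $U$ proportional to $e^{-|u|/s}$, and put
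\[
x_s=\sum_{u\in U}\nu(u)\,u\,o\in C .
\]

Let $E=\sum_u\nu(u)\,K_U(1+|u|)^{d-1}$. Then $x_s\leq E\,o$, and $x_s\geq E^{-1}o$ by Jensen's inequality. By polynomial growth, the terms with $|u|>s^2$ contribute $o(1)$ to $E$. So $E=O(s^{2d-2})$, and $d_\Om(o,x_s)\leq2\log E<4d\log s$ for large $s$.

For $h\in U$, left translation by $h$ changes $\nu$ by a factor at most $e^{|h|/s}$. So $\delta_h(x_s)\leq|h|/s$. Hence $\|g^k\|_{x_s}\leq e$ for $g\in A$ and $0\leq k\leq s$. The map $k\mapsto g^k$ is polynomial of degree less than $d$. Lagrange interpolation at the points $j\lfloor s/d\rfloor$, $0\leq j<d$, gives $\|g-1\|_{x_s}\leq K/s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusps}]
Apply Theorem \ref{growth}(3) with $R=4d\log s$ and $r=\frac12\log s$. There is an integer $N$ such that, for all large $s$, the ball $B_M(o,R)$ is covered by $N$ sets of diameter at most $r$.

Take $N+1$ maximal unipotent subgroups, with finite generating sets, and let $s$ be large. Two of the points given by Lemma \ref{average} are at distance at most $r$ in $M$. Call the two subgroups $U$ and $U'$. After conjugating $U'$, the two points are at distance at most $r$ in $\Om$. By \eqref{lip}, there is then a point $x$ at which the generators of both groups satisfy $\|g-1\|_x\leq Ks^{-1/2}<\e_0$.

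By Fact \ref{zass}, the group generated by $U$ and $U'$ is triangular over $\mathbb C$. It is generated by unipotent elements, so it is unipotent. By maximality, $U=U'$. So there are at most $N$ conjugacy classes.
\end{proof}

\subsection{Integral groups}

Let $\xi$ be a linear form in the interior of $\Cb{}^*$, with trivial stabilizer in $\G$. The \emph{Dirichlet--Lee domain} of $\xi$ is the image in $\Om$ of the cone
\[
D_\xi=\{x\in C:\ \xi(x)\leq\xi(\g x)\ \text{for all }\g\in\G\}.
\]
By a theorem of Lee, it is a convex fundamental domain; see \cite[Section 4]{Mar12}.

\begin{theo}\label{integral}
If $\G\subset\mathrm{GL}_d(\Z)$, then $D_\xi$ is the intersection of $C$ with a polyhedral cone contained in $\Cb$.
\end{theo}

We first show that the points at infinity can be chosen rational.

\begin{lemm}\label{rational}
If $\G\subset\mathrm{GL}_d(\Z)$, the vectors $c(v)$ in the proof of Proposition \ref{signed} can be taken in $\mathbb Q^d$.
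\end{lemm}

\begin{proof}
That proof only uses that the $c(v)$ are cusp vectors, are equivariant, and satisfy \eqref{small}. Let $S=S(v)$. For $g\in S$, the integer matrix $g-1$ has spectral radius less than $1$, so it is nilpotent. Thus $\fn=\fu$, and the logarithms of the elements of $S$ are rational.

Run the construction of $T$ in Proposition \ref{vector}, taking each $Y$ of the form $\log g$ with $g\in S$, the parameter $s$ an integer, and $b_s=1$. We get a rational positive operator $T=Y^kP$, where $Y$ and the positive operator $P$ come from the last step. Fix a rational $x_0\in C$ and put $w=Px_0$. Then $\exp(sY)w\in\Cb$ for all $s\in\Z$, and $Y^kw=Tx_0$. So the proof of (c) applies to $w$, with $s=\lceil\sqrt t\,\rceil$. Hence (b) and (c) hold for every $c\in F(S)$ such that $Tx_0\leq Kc$.

Let $F'$ be the intersection of $\Cb$ with the span of the rational points of $F(S)$. It contains $Tx_0$, and it is preserved by $S$ and by the stabilizer of $v$. So every point of its relative interior is a cusp vector. By Lemma \ref{bary}, the point $c_{F'}(v)$ satisfies \eqref{small}, which is an open condition in this relative interior. Take a rational point of $F'$ close to it, and average over the finite stabilizer of $v$. Do this for one vertex in each orbit, and extend by equivariance.
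\end{proof}

The last step is close to the arguments of Looijenga \cite{Loo}. We state it without any rationality assumption.

\begin{lemm}\label{dickson}
Let $\Pi\subset\Cb$ be the convex cone generated by vectors $w_1,\dots,w_N$ whose $\G$-orbits are closed and discrete in $V$. If $C\subset\G\cdot\Pi$, then $D_\xi$ is the intersection of $C$ with a polyhedral cone contained in $\Cb$.
\end{lemm}

\begin{proof}
For each $i$, the numbers $\xi(\g w_i)$ take finitely many values below any given bound. By Dickson's lemma, every subset of $\mathbb N^N$ has finitely many minimal elements. So there are $\g_1,\dots,\g_k\in\G$ with the following property: for every $\g\in\G$ there is $j$ such that $\xi\circ\g\geq\xi\circ\g_j$ on $\Pi$. Put
\[
\Pi_j=\g_j\{p\in\Pi:\ \xi(\g_jp)\leq\xi(\g_ip)\ \text{for }i=1,\dots,k\}.
\]
These cones are polyhedral, and their points satisfy all the inequalities that define $D_\xi$. So does their convex hull. It remains to show that $D_\xi\subset\bigcup_j\Pi_j$.

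Let $x\in D_\xi$ lie outside the hyperplanes $\{\xi=\xi\circ\g\}$, $\g\neq1$. Write $x=\g p$ with $p\in\Pi$, and choose $j$ as above. Then $\xi(\g_j\g^{-1}x)\leq\xi(x)$. This forces $\g=\g_j$, so $x\in\Pi_j$. Such points $x$ are dense in $D_\xi$, which is convex with nonempty interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
Let $\Pi$ be generated by the vertices of the $\sigma_i$, chosen as in Lemma \ref{rational}. A rational vector has a closed discrete orbit. So does a vector $w\in C$, because $\|\g\|_w=|\g w|_w$. Lemma \ref{dickson} applies.
\end{proof}

\begin{rem}
Cusp vectors need not have closed discrete orbits. Consider the lattice of $\mathrm{SL}_3(\R)$ formed by the matrices over $\Z[\sqrt2]$ that preserve the antidiagonal form, Hermitian for Galois conjugation. It acts on the positive definite symmetric matrices. Its upper unipotent subgroup fixes a single ray of $\Cb$. The element $\mathrm{diag}(u,u^{-2},u)$, with $u=3+2\sqrt2$, multiplies this ray by $u^2$. So Lemma \ref{dickson} does not remove the signs of Theorem \ref{I2} in general.
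\end{rem}

\end{document}
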